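\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step} #1.}

\begin{document}
\title{\sc Quasicrystalline ground states for an open set of finite-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider identical particles in $\R^3$ at zero temperature, interacting through a site energy that has finite range and is invariant under all isometries. We exhibit a non-empty \textit{open} set of such interactions, in a $C^k$ norm, for which no periodic configuration is a ground state. For each of them the least energy per particle is attained by an octagonal quasicrystal, which consists of two mutually twisted and slightly modulated lattices. The excess energy of an arbitrary configuration bounds the sum of its squared local distances from this quasicrystal. Thus non-periodic order requires no fine tuning, and periodicity is not generic among short-range interactions. The proof combines cell-wise rigidity with a simultaneous linearisation and homogenisation, which is iterated until it becomes exact.
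\end{abstract}

\tableofcontents

\section{Introduction}

We consider a system of identical classical particles with a hard core. A \textit{configuration} is a set $X\subset\R^3$ whose points are more than $1/2$ apart, and the energy of a finite configuration is
\begin{equation}\label{energy}
\E(X):=\sum_{x\in X}V(X,x).
\end{equation}
The site energy $V(X,x)$ depends smoothly on the particles within a fixed distance $R$ of $x$, and it is invariant under isometries. Pair potentials, bond-angle potentials and embedded-atom models of finite range are all of this form.

The crystal problem is to explain why minimisers of such energies tend to be periodic, see \cite{Radin87,BL}. It has been known since the 1980s that specially designed short-range interactions can have only non-periodic ground states \cite{Radin86}. Interactions are never known exactly, however, and non-periodic order can be destroyed by arbitrarily small perturbations \cite{MR86}. This leads to the stability problem for quasicrystals, which goes back to Radin and Mi\k{e}kisz: \textit{is there a finite-range interaction whose ground states remain non-periodic under all small finite-range perturbations?} Our aim is to answer this question affirmatively for particles in continuous space.

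\paragraph{Summary and discussion of the result.}
Stack square lattices so that each is turned by $45^\circ$ against the previous one. The even layers form one three-dimensional lattice and the odd layers form another. The two are incommensurate, and we allow any horizontal shift between them. We start from a smooth site energy $V^0$ that has these stacks as its non-degenerate natural states.

Now let $V$ be \textit{any} site energy close to $V^0$. Each lattice exerts a small oscillating load on the other, and responds with a displacement of the two-scale form
\[
y(s)=As+U\bigl(\theta(s)\bigr).
\]
Here $A$ is a matrix close to the identity, and the fast variable $\theta(s)$ is the position of the site $s$ in the period cell of the other lattice. We prove (Theorem~\ref{T1}) that $A$, $U$ and a number $e_*$ can be chosen so that
\begin{equation}\label{intro}
\E(X)\ \geq\ e_*\,\#X+c\sum_{x\in X}d(X,x)^2\qquad\text{for every finite configuration }X.
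\end{equation}
The quantity $d(X,x)$ is the distance between the surroundings of $x$ and a piece of the modulated stack. The modulated stack has energy $e_*$ per particle and has no horizontal period. Consequently every periodic configuration has strictly larger energy per particle (Theorem~\ref{T2}).

No reference lattice is imposed in \eqref{intro}. Vacancies, dislocations, grain boundaries and periodic approximants of any size are all admitted as competitors. When the defects are confined to separated pores, the excess energy also controls the deviation from one global orientation (Theorem~\ref{T3}).

The perturbation $V-V^0$ is arbitrary, but our $V^0$ is a many-body interaction. We make no claim about pure pair potentials, lattice gases or positive temperature.

\paragraph{Connection to lock-in and to twisted layers.}
Octagonal order has been observed in alloys \cite{WCK}, and a dodecagonal analogue occurs in twisted bilayer graphene \cite{Ahn}. The usual obstacle to the stability of incommensurate order is lock-in. In the Frenkel--Kontorova model, for instance, the mean spacing varies with the parameters and sticks at rational values \cite{Aubry}.

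The following heuristic explains why this does not happen here. A screw motion exchanges the two lattices, and every admissible $V$ respects it. Hence the energy has no term that is linear in the relative strain of the two lattices. Reaching a commensurate state with denominator $q$ takes a strain of order at least $q^{-2}$, and so costs at least of order $q^{-4}$. The possible gain is a Fourier coefficient of order $q$ of a small smooth function, which is much less. The symmetry part of this reasoning is familiar from the Landau theory of quasicrystals \cite{Bak,Levine}.

\paragraph{Methods and previous results.}
Parts of our argument resemble the scheme that Cherdantsev, Cherednichenko and Neukamm \cite{CCN} developed for high-contrast elastic composites under small loads. They split a deformation, cell by cell, into a part dictated by the stiff component and a remainder. They control both by geometric rigidity \cite{FJM} applied on single cells, and then linearise and homogenise in one step. In our setting the first part is the best local fit by a modulated stack, the defects play the role of the pores, and $V-V^0$ is the small load. Their extension argument for perforated domains is used directly in Theorem~\ref{T3}.

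An asymptotic statement would not suffice here, because periodic approximants come arbitrarily close to $e_*$. We therefore make the two-scale ansatz exact by a Newton scheme \cite{Moser66}. The linearised problem is conjugated by the derivatives of the approximate solution, as in the work of Kozlov \cite{Kozlov}, Moser \cite{Moser88} and de la Llave \cite{Llave}. Modulation functions for relaxed incommensurate layers were studied in \cite{CLM}. All these works concern fields or particles with fixed labels.

The main new ingredient is Proposition~\ref{P1}. It redistributes the energy between nearby particles so that the modulated stack becomes a critical point of \textit{each} site energy separately. This is a continuum version of passing to an $m$-potential in the sense of \cite{HS}, and it allows us to treat arbitrary defects.

Periodic ground states were obtained for robust classes of potentials by Theil \cite{Theil}, E and Li \cite{EL}, and Flatley and Theil \cite{FT}. On the non-periodic side, Radin's continuum model \cite{Radin86} is built from an aperiodic tiling. The band-limited potentials of S\"ut\H{o} \cite{Suto} have infinite range, and have periodic as well as non-periodic ground states. For lattice gases, non-periodic ground states are generic in spaces of long-range interactions \cite{MR89}. The closest stability result that we know is due to Mi\k{e}kisz \cite{Mie97}, who constructed finite-range lattice gases whose non-periodic ground state survives certain two-body perturbations. We know of no earlier example of an open set of finite-range interactions in continuous space without periodic ground states.

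\paragraph{Organisation of the paper.}
Section~\ref{S2} describes the stacks and the admissible interactions. Section~\ref{S3} contains the statements: first local rigidity, then the results on ground states, and finally long-range order in the presence of pores. The proofs occupy Section~\ref{S4}.

\subsection{Notation}
\begin{itemize}
\item $P:=\R^2\times\{0\}$ is the horizontal plane, which we identify with $\R^2$. The horizontal part of $s\in\R^3$ is $s^\parallel$. The rotation by $\pi/4$ about $e_3$ is denoted by $K$.
\item $B_r(x)$ is an open ball. Two sets are \textit{$\delta$-close on $B$} if each point of either set that lies in $B$ is within distance $\delta$ of the other set.
\item $\zeta$ is a fixed smooth radial function on $\R^3$, positive in $B_3(0)$ and zero elsewhere.
\item $\nu$ is a large fixed integer, chosen in Section~\ref{S42}.
\item The constants $c$, $C$ and those implied by $\lesssim$ may depend on $V^0$ and $R$, and on the order of the norms involved. Dependence on a radius $r$ is shown by a subscript.
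\end{itemize}

\section{Geometric and constitutive setup}\label{S2}

\noindent{\bf The layer geometry.}
Set $\Lambda_0:=\Z^2\times4\Z$ and $\Lambda_1:=K\Lambda_0+2e_3$, and
\[
S_\varphi:=(\Lambda_0+\alpha)\cup(\Lambda_1+\beta),\qquad\varphi=(\alpha,\beta)\in P\times P.
\]
The points of $S_\varphi$ are called \textit{sites}, and the two parts are the \textit{sublattices} $0$ and $1$. When we differentiate with respect to $\varphi$, each site travels with its sublattice.

Let $G$ be the group of isometries that map one of the sets $S_\varphi$ to another. It is generated by the horizontal translations, the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$, and the screw motion $x\mapsto Kx+2e_3$, which exchanges the sublattices. The translations by $P+4\Z e_3$ form a normal subgroup $G_0$ of finite index.

The \textit{phase} of a site is the following point of the torus $\T:=P/K\Z^2$:
\[
\theta(s):=s^\parallel-\beta\ \text{ on sublattice }0,\qquad\theta(s):=K^{-1}(s^\parallel-\alpha)\ \text{ on sublattice }1.
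\]
If $s$ lies in sublattice $i$, its four nearest neighbours are $s\pm K^ie_l$, $l=1,2$, and their phases are $\theta(s)\pm e_l$.

A $G_0$-invariant function $F$ of $(S_\varphi,s)$ amounts to two functions on $\T$, one for each sublattice. We write $\langle F\rangle$ for the average of their integrals. By Weyl's equidistribution theorem, for continuous $F$ this is also the limit of the averages over the sites in large balls. Hence
\begin{equation}\label{transport}
\Bigl\langle\sum_{s'}t_{ss'}\Bigr\rangle=\Bigl\langle\sum_{s'}t_{s's}\Bigr\rangle
\end{equation}
for each $G_0$-invariant $t_{ss'}$ that vanishes when $|s-s'|$ is large.

On $\T$ we use the difference operator
\[
\Delta\psi(\theta):=\sum_{l=1,2}\bigl(\psi(\theta+e_l)+\psi(\theta-e_l)-2\psi(\theta)\bigr).
\]
On the character with frequency $k\in K\Z^2\setminus\{0\}$ it acts as multiplication by $-4\sum_l\sin^2(\pi k_l)$. The $k_l$ are integer multiples of $1/\sqrt2$, and $\dist(n/\sqrt2,\Z)\geq c/|n|$ for integers $n\neq0$. Therefore
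\begin{equation}\label{dioph}
\|\Delta^{-1}\psi\|_{H^m(\T)}\lesssim\|\psi\|_{H^{m+2}(\T)}\qquad\text{if }\int_\T\psi=0.
\end{equation}

\noindent{\bf The modulated structures.}
A \textit{modulation} is a pair $g=(U,A)$. Here $A=\mathrm{diag}(a,a,a')$, and $U:\T\to P$ satisfies $U(M\theta)=MU(\theta)$ for the eight linear symmetries $M$ of the square lattice. We identify $g$ with the element $(U,A-I)$ of a linear space, and put $|g|_m:=\|U\|_{H^m(\T)}+|A-I|$. Only small values of $|g|_\nu$ will occur. Define
\[
y_\varphi(s):=As+K^iU(\theta(s))\ \text{ on sublattice }i,\qquad Y_\varphi:=y_\varphi(S_\varphi).
\]
This construction is $G$-covariant: if $S_\varphi$ is moved by an element $x\mapsto Mx+t$ of $G$, then $Y_\varphi$ is moved by $x\mapsto Mx+At$.

Let $\M_g$ be the set of all images $h(Y_\varphi)$ under isometries $h$. The elements of $\M_0$ are called \textit{ideal}. A common shift of $\alpha$ and $\beta$ merely translates $Y_\varphi$, so $\M_g$ is described locally by eight parameters. Its tangent space at $Y_\varphi$ is
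\begin{equation}\label{J}
J_\varphi:=\bigl\{s\mapsto t+\omega\times y_\varphi(s)+\partial_\beta y_\varphi(s)\,b\ :\ t,\omega\in\R^3,\ b\in P\bigr\}.
\end{equation}
For $x\in X$ we denote by $d^g_r(X,x)$ the least $\delta$ such that $X$ is $\delta$-close on $B_r(x)$ to some element of $\M_g$, truncated at $1$.

\smallskip
\noindent{\bf The interaction.}
A \textit{local function of range $R$} is a real function $F(X,x)$, $x\in X$, that is invariant under isometries and depends only on $X\cap B_R(x)$. We write $\|F\|_m$ for the supremum of its partial derivatives of order at most $m$ with respect to the particle positions, taken over all finite configurations. The local functions of range $R$ with $\|F\|_m<\infty$ form a Banach space.

The reference energy $V^0$ is subject to the following assumptions.
\begin{itemize}
\item[(V1)] $V^0$ is a local function of range $R$, and $\|V^0\|_m<\infty$ for all $m$.
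\item[(V2)] $V^0(X,x)=0$ for ideal $X$, and $V^0(X,x)\geq c_0\,d^0_8(X,x)^2$ for all $X$ and $x$, with $c_0>0$.
\end{itemize}
Lemma~\ref{L2} shows that such energies exist for all sufficiently large $R$.

\smallskip
\noindent{\bf Transfers of energy.}
A \textit{transfer} is an isometry-invariant function $T(X,x,x')$, $x,x'\in X$, which for some $\rho$ depends only on $X\cap B_\rho(x)$ and vanishes for $|x-x'|\geq\rho$. Its divergence is the local function
\[
\Div T(X,x):=\sum_{x'\in X}\bigl(T(X,x,x')-T(X,x',x)\bigr).
\]
Replacing $V$ by $V-\Div T$ leaves the energy \eqref{energy} of every finite configuration unchanged.

\section{Main results}\label{S3}

\subsection{Cell-wise rigidity and the local decomposition}

The first lemma says that a single cell determines a modulated structure, and that small errors on single cells add up to small errors on larger sets. It also provides the splitting of a configuration into a best fit and a remainder.

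\begin{lemma}\label{L1}
There are $\delta_2>\delta_1>0$ such that the following holds for $|g|_\nu\leq\delta_1$.
\begin{enumerate}[(a)]
\item Let $Y=h(Y_\varphi)$ and $Y'=h'(Y_{\varphi'})$ be $\delta$-close on $B_3(x)$, where $x\in Y$ and $0\leq\delta\leq2\delta_2$. Then the representation of $Y'$ can be changed, by an element of $G$ and by adding lattice vectors to $\alpha'$ and $\beta'$, so that
\[
|\varphi-\varphi'|+\sup_{B_1(x)}|h^{-1}-h'^{-1}|\lesssim\delta.
\]
In particular, $Y$ and $Y'$ are $C_r\delta$-close on each $B_r(x)$, and representations are unique up to such changes.
\item For every configuration $X$ and every $r\geq7$,
\[
d^g_r(X,x)\leq C_r\max\bigl\{d^g_7(X,x'):x'\in X\cap B_{r+10}(x)\bigr\}.
\]
If $X\neq\emptyset$ and $d_7^g(X,\cdot)$ vanishes identically, then $X\in\M_g$.
\item Let $d^0_5(X,x)\leq\delta_1$. Among the $Y\in\M_g$ that are $\delta_2$-close to $X$ on $B_4(x)$, there is a unique minimiser $Y_x$ of
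\[
\sum_{x'\in X}\zeta(x'-x)\,\dist^2(x',Y).
\]
It depends smoothly and equivariantly on $X$, and $Y_x=X$ if $X\in\M_g$. For $r\geq4$ it is $C_r(d^0_{r+1}(X,x)+|g|_\nu)$-close to $X$ on $B_r(x)$. Its derivative at $X=Y_\varphi$, $x=y_\varphi(s)$, is a linear projection $\pi_s$ of the displacement fields onto $J_\varphi$.
\end{enumerate}
\end{lemma}

For a local function $F$ we write $dF_s[u]$ and $d^2F_s[u,u']$ for the derivatives of $F(Y_\varphi,y_\varphi(s))$ when each particle $y_\varphi(s')$ is displaced in the direction $u(s')$ or $u'(s')$.

\begin{lemma}\label{L2}
\begin{enumerate}[(a)]
\item For $r\geq1$ and $0<\delta<1/4$ there are $\delta'>0$ and a smooth local function $\chi$ with values in $[0,1]$, such that $\chi=0$ where $d^0_r>\delta$ and $\chi=1$ where $d^0_{r+4}\leq\delta'$.
\item There exist $R$ and $V^0$ satisfying (V1) and (V2).
\item For any such $V^0$ and for $g=0$, the form $Q^0_s:=d^2V^0_s$ has $J_\varphi$ in its kernel, and
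\begin{equation}\label{Q0}
Q^0_s[u,u]\geq c\min_{j\in J_\varphi}\ \max_{|s'-s|\leq15/2}|u(s')-j(s')|^2.
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Ground states under small perturbations}

Our main result is the following.

\begin{theorem}\label{T1}
Let $V^0$ satisfy (V1) and (V2). There are $k\in\mathbb N$ and $\delta>0$ with the following property. For every local function $V$ of range $R$ with $\|V-V^0\|_k<\delta$ there are a modulation $g$ and a number $e_*$ such that
\begin{equation}\label{main}
\E(X)-e_*\,\#X\ \geq\ c_r\sum_{x\in X}d^g_r(X,x)^2,\qquad c_r>0,
\end{equation}
for all $r\geq7$ and all finite configurations $X$. Moreover, $|g|_\nu+|e_*|\to0$ as $\|V-V^0\|_k\to0$.
\end{theorem}

The \textit{energy per particle} of an infinite configuration is the limit of the averages of $V(X,x)$ over $X\cap B_L(0)$ as $L\to\infty$. A configuration is \textit{periodic} if it has three linearly independent periods.

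\begin{theorem}\label{T2}
Let $V$, $g$ and $e_*$ be as in Theorem~\ref{T1}.
\begin{enumerate}[(a)]
\item (Minimal energy). Every $Y\in\M_g$ has energy per particle $e_*$, and
\[
e_*N\leq\inf_{\#X=N}\E(X)\leq e_*N+CN^{2/3}.
\]
\item (Almost minimisers). Suppose that $\#X_N=N$ and $\E(X_N)=e_*N+o(N)$. For all $r\geq7$ and $\eta>0$, the proportion of particles $x\in X_N$ with $d^g_r(X_N,x)>\eta$ tends to zero.
\item (Non-periodicity). The periods of $Y_\varphi$ are exactly the multiples of $4a'e_3$, and $Y_{(0,0)}$ is invariant under the eightfold screw motion $x\mapsto Kx+2a'e_3$. Every non-empty periodic configuration has energy per particle strictly greater than $e_*$.
\end{enumerate}
\end{theorem}

The proof rests on two propositions. Consider the mean energy
\[
\I(g):=\bigl\langle V(Y_\varphi,y_\varphi(s))\bigr\rangle,
\]
and define the field $f$ by $\sum_{s'}dV_{s'}[u]=\sum_sf(s)\cdot u(s)$ for finitely supported $u$. The field $f$ is $G$-covariant. It is horizontal, because each layer lies in a mirror plane of $Y_\varphi$. So it has the same form as the term $K^iU(\theta(s))$, and we identify it with a function on $\T$. By \eqref{transport}, the $L^2$-gradient of $\I$ is
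\[
\F(g):=(f,\partial_A\I),\qquad\text{and we put}\quad|\F(g)|_m:=\|f\|_{H^m(\T)}+|\partial_A\I|.
\]
Set $k:=31\nu$ and
\[
\e:=\|V-V^0\|_k+|g|_\nu.
\]
A family of coefficients that depends on $V$ and $g$ is called \textit{tame} if, for small $\e$, its $C^m$ norm as a function of $\varphi$ is $\lesssim1+|g|_{m+\nu}$ for all $m\leq29\nu$.

\begin{proposition}\label{P1}
If $\e$ is small, there is a transfer $T$, of range bounded in terms of $R$, such that $\widetilde V:=V-\Div T$ has the following properties.
\begin{enumerate}[(a)]
\item $\|\widetilde V-V^0\|_3\lesssim\e$.
\item $\widetilde V(Y,x)=\I(g)$ for all $Y\in\M_g$ and $x\in Y$.
\item The coefficients of $d\widetilde V_s$ and their first derivatives in $\varphi$ are $\lesssim|\F(g)|_\nu$.
\item The coefficients of $d^2\widetilde V_s$ are tame.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P2}
For each $\eta>0$ there is $\delta>0$ such that, whenever $\|V-V^0\|_k<\delta$, the equation $\F(g)=0$ has a solution with $|g|_\nu\leq\eta$.
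\end{proposition}

\subsection{Long-range order in perforated configurations}

Estimate \eqref{main} is local. It becomes global when the defects are isolated. Fix $\rho\geq1$, and let $\Omega$ be an open ball of radius at least $10$. Let $\Omega^0\subset\Omega$ be a union of closed balls of radius $\rho$ (the pores), at distance at least $10$ from each other and from $\partial\Omega$. Put $\Omega^1:=\Omega\setminus\Omega^0$.

\begin{theorem}\label{T3}
Let $V$, $g$ and $e_*$ be as in Theorem~\ref{T1}. There are $\eta>0$ and $C_\rho$, independent of $\Omega$ and of the number of pores, with the following property. Let $X$ be finite, and call $x\in X$ regular if $d^g_{20}(X,x)\leq\eta$. Suppose that each point of $\Omega^1$ is within distance $2$ of a regular particle. Then the structures realising $d^g_{20}(X,x)$ have representations $h_x(Y_{\varphi_x})$ whose linear parts $M_x$ satisfy
\[
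\sum_{x\in\Omega^1\ \mathrm{regular}}|M_x-M|^2\leq C_\rho\bigl(\E(X)-e_*\,\#X\bigr)
\]
for a single orthogonal matrix $M$.
\end{theorem}

\section{Proofs}\label{S4}

We begin with the two lemmas. Sections~\ref{S42} and~\ref{S43} are devoted to the propositions, and the theorems are deduced in Section~\ref{S44}.

\subsection{Proofs of Lemma~\ref{L1} and Lemma~\ref{L2}: rigidity and the reference energy}

\begin{proof}[Proof of Lemma~\ref{L1}]
\step1 Part (a).

An ideal structure is determined by six of its points: a point $x$, its four nearest neighbours, and a point of an adjacent layer. The first five fix the sublattice through $x$, and the sixth fixes the other one. The sixth point can be chosen within distance $\sqrt{9/2}$ of $x$.

Likewise, for $g=0$, an element of $J_\varphi$ that vanishes at these six sites is zero. Hence the map from the eight parameters to the six positions is an immersion, uniformly in $\varphi$, and this remains true for small $|g|_\nu$. The map is therefore bi-Lipschitz on parameter balls of a fixed size.

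It remains to show that, if $\delta_2$ is small, the parameters of $Y$ and $Y'$ can be brought into one such ball. Otherwise we take a sequence of counterexamples with $\delta\to0$ and $|g|_\nu\to0$. After applying an isometry and changing the representations, we may assume that all parameters converge. The two limits are ideal and share six points as above, so they coincide. The isometry that relates their representations belongs to $G$ by the definition of $G$. This is a contradiction.

\step2 Part (b).

Let $\delta$ be the maximum on the right-hand side. We may assume that it is small in terms of $r$. For $x'\in X\cap B_{r+10}(x)$ let $Y^{x'}$ realise $d^g_7(X,x')$. If $|x'-x''|\leq3$, then $Y^{x'}$ and $Y^{x''}$ are $2\delta$-close on $B_{7/2}(x'')$. By (a) their parameters differ by $O(\delta)$.

Each point of $Y^x\cap B_{r+3}(x)$ is joined to the point of $Y^x$ nearest to $x$ by a chain of at most $C_r$ points of $Y^x\cap B_{r+8}(x)$, with steps of length at most $5/2$. Indeed, one can first move from layer to layer and then within a layer. By induction along the chain, each of its points is within $C_r\delta$ of a particle $x'$ for which $Y^{x'}$ is $C_r\delta$-close to $Y^x$ on $B_{r+10}(x)$.

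Conversely, each $x''\in X\cap B_r(x)$ is within distance $2$ of $Y^x$, hence within distance $3$ of such a particle $x'$. So $x''$ is within $\delta$ of $Y^{x'}$ and within $C_r\delta$ of $Y^x$. This proves the inequality.

If $d_7^g(X,\cdot)=0$, then $X$ agrees on each $B_r(x)$ with an element of $\M_g$. By (a) this element does not depend on $r$.

\step3 Part (c).

By (a), all competitors lie in one parameter ball. There the function to be minimised is a weighted sum of squared distances between particles and labelled points of $Y$. For $g=0$ and ideal $X$ it vanishes at one point, where its Hessian is positive definite by Step~1. Hence it is uniformly convex on the ball if $\delta_2$ is small.

For $\delta_1\ll\delta_2$, the implicit function theorem gives the minimiser and its smooth dependence on $X$. The distance estimate follows from its Lipschitz dependence on $X$ and $g$. Equivariance follows from uniqueness. At $X=Y_\varphi$ all residuals vanish, so the derivative is the weighted least-squares projection onto $J_\varphi$.
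\end{proof}

\begin{proof}[Proof of Lemma~\ref{L2}]
\step1 Part (a).

Let $\psi\geq0$ be a non-zero smooth radial function supported in $B_{\delta/2}(0)$. Let $w\geq0$ be smooth and radial, equal to $1$ on $B_{r+1}(0)$ and supported in $B_{r+2}(0)$. The ideal structures through $x$ are $S=x+MS_{(0,\beta)}$, with $(M,\beta)\in\mathrm O(3)\times\T$. Put
\[
N(X,S):=\int w(\xi-x)\Bigl(\sum_{x'\in X}\psi(\xi-x')-\sum_{s\in S}\psi(\xi-s)\Bigr)^2d\xi .
\]
If $X$ and $S$ are not $\delta$-close on $B_r(x)$, then $N(X,S)\geq n_0:=\int\psi^2$.

Let $\kappa_1$ be smooth, positive on $(-\infty,n_0)$ and zero elsewhere. Then $\int\kappa_1(N(X,S))\,dM\,d\beta$ is a smooth local function. It vanishes where $d_r^0>\delta$. Since $N$ is Lipschitz in the particle positions and in $(M,\beta)$, it exceeds a positive constant where $d^0_{r+4}$ is small enough. Composing it with a suitable smooth function of one variable gives $\chi$.

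\step2 Part (b).

Take $\chi$ from (a), with $r=12$ and small $\delta$. Let $w\geq0$ be smooth and radial, equal to $1$ on $B_9(0)$ and supported in $B_{10}(0)$. With $Y_x$ defined for $g=0$, set
\[
V^0(X,x):=\chi(X,x)\sum_{x'\in X}w(x'-x)\,\dist^2(x',Y_x)+1-\chi(X,x).
\]
Where $\chi\neq0$, the points of $X$ and $Y_x$ in $B_{10}(x)$ are matched one to one by small displacements. So the sum is smooth and at least $d_8^0(X,x)^2$. It vanishes for ideal $X$. Thus (V1) and (V2) hold.

\step3 Part (c).

The function $V^0$ is non-negative and vanishes on $\M_0$, which gives the claim about the kernel. Apply (V2) to the configuration $\{s'+tu(s')\}$ for finitely supported $u$. By Lemma~\ref{L1}(a), near $s$ the closest ideal structure has the form $\{s'+tj(s')+O(t^2)\}$ with bounded $j\in J_\varphi$. Dividing by $t^2$ and letting $t\to0$, we obtain \eqref{Q0}.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}: redistribution of the energy}\label{S42}

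All quantities attached to sites, or to pairs of sites, are understood to be $G_0$-covariant and to involve only sites within a bounded distance. A linear functional of the displacement $u$ is called \textit{neutral} if it vanishes on $J_\varphi$. For two families of neutral functionals we write $\ell\sim\ell'$ if
\[
\ell_s-\ell'_s=\sum_{s'}(\tau_{ss'}-\tau_{s's})\qquad\text{with neutral }\tau_{ss'}.
\]
In other words, a neutral term may be \textit{moved} from a site to a nearby site without changing the equivalence class. For a site $s$ and a site $s'$ in sublattice $i$ we use the weights
\[
\eta_i(s,s'):=\zeta(s-s')\Big/\sum_{s''\text{ in sublattice }i}\zeta(s-s'').
\]
They are smooth in $\varphi$, and their sum over $s'$ is $1$.

In this section and the next, all coefficients are built from $V$, $U$ and $A$ by a fixed finite number of operations. These are sums, products, composition with smooth functions or with derivatives of $V$, differentiation, affine changes of argument, integration over $\T$, and $\Delta^{-1}$. By \eqref{dioph} and the standard product and composition inequalities \cite{Moser66}, each operation preserves bounds of the form $C(1+|g|_{m+\mathrm{const}})$ on the $C^m$ norm. Each loses a number of derivatives that does not depend on $m$. We fix $\nu$ so that it exceeds the total loss by at least $10$.

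\begin{proof}[Proof of Proposition~\ref{P1}]
\step1 Extension of data on $\M_g$ to transfers.

Let numbers $t_{ss'}$ and neutral functionals $\tau_{ss'}$ be given. Assume that they are $G$-covariant and involve only sites within distance $\rho$ of $s$. Take $\chi$ from Lemma~\ref{L2}(a), with $r=\rho+5$ and small $\delta$. For small $\e$ it equals $1$ near $\M_g$.

Where $\chi(X,x)\neq0$, write $Y_x=h(Y_\varphi)$. Each site $s''$ in the relevant range is then matched with exactly one nearby particle $z(s'')\in X$. For $x=z(s)$ and $x'=z(s')$ put
\begin{equation}\label{extension}
T(X,x,x'):=\chi(X,x)\bigl(t_{ss'}+\tau_{ss'}[h^{-1}z-y_\varphi]\bigr),
\end{equation}
and put $T:=0$ in all other cases. By Lemma~\ref{L1}(a) and $G$-covariance, this does not depend on the representation of $Y_x$. So $T$ is a transfer. Its value on $Y_\varphi$ is $t_{ss'}$. If $t=0$, its derivative there is $\tau_{ss'}[u-\pi_su]=\tau_{ss'}[u]$.

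\step2 Equalising the values.

By covariance, $V(Y_\varphi,y_\varphi(s))=v_0(\theta(s))$ for one function $v_0$ on $\T$, which is invariant under the symmetries of the square. Let $\psi:=\Delta^{-1}(v_0-\I(g))$. Put $t_{ss'}:=-\psi(\theta(s))$ if $s'$ is a nearest neighbour of $s$, and $t_{ss'}:=0$ otherwise. Then
\[
\sum_{s'}(t_{ss'}-t_{s's})=\Delta\psi(\theta(s)).
\]
Let $T_0$ be given by \eqref{extension} with $\tau=0$. Then $V-\Div T_0$ equals $\I(g)$ on $\M_g$. Its derivative
\[
\ell_s[u]:=d(V-\Div T_0)_s[u]=:\sum_{s'}c(s,s')\cdot u(s')
\]
is therefore neutral. It is also $G$-covariant, and $\sum_sc(s,s')=f(s')$. Steps 3--6 show that $\ell$ is equivalent to a family of size $O(|\F(g)|_\nu)$.

\step3 Splitting of the displacement.

Let $n$ be a site of sublattice $0$. We parametrise $J_\varphi$ by $q=(\omega,v,b)\in\R^3\times\R^3\times P$ through
\[
j^{n,q}(s):=v+\omega\times(y_\varphi(s)-An)+\partial_\beta y_\varphi(s)\,b .
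\]
Given $u$, define $q(n)$ by $\pi_nu=j^{n,q(n)}$. If $u\in J_\varphi$, then
\begin{equation}\label{rigid}
q(n)=(\omega,\,t+\omega\times An,\,b)\qquad\text{with constant }\omega,t,b.
\end{equation}
We call fields $q$ of this form \textit{rigid}. They are affine in $n$, and they form a translation-invariant space. Any linear expression in $q$ that vanishes on rigid fields is neutral.

Split $u=\hat u+\check u$, where $\hat u(s):=\sum_n\eta_0(s,n)j^{n,q(n)}(s)$. Then $\check u(s)$ is neutral, and
\[
\ell_s[u]=\sum_{s'}c(s,s')\cdot\check u(s')+\ell_s[\hat u].
\]
We move each term of the sum to the site $s'$. We distribute the last term over sublattice $0$ with the weights $\eta_0(s,n)$. Thus $\ell$ is equivalent to the sum of $f(s)\cdot\check u(s)$ and a family supported on sublattice $0$, of the form
\begin{equation}\label{onelattice}
\sum_{p\in\Lambda_0}c_p(\theta(n))\cdot q(n+p).
\end{equation}
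The sum is finite. For each $\theta$, the coefficients $(c_p(\theta))_p$ annihilate the rigid fields, and this linear condition does not depend on $\theta$.

The total coefficient of $q(n)$, summed over all sites, is $\gamma(\theta(n))$, where $\gamma(\theta):=\sum_pc_p(\theta-p^\parallel)$. By construction,
\begin{equation}\label{gamma}
\gamma(\theta(n))\cdot q=\sum_s\eta_0(s,n)\,f(s)\cdot j^{n,q}(s).
\end{equation}
In particular, $\gamma$ is linear in $f$.

\step4 The oscillating part of \eqref{onelattice}.

Write $c_p=\bar c_p+\Delta\psi_p$, where a bar denotes the mean over $\T$ and $\bar\psi_p=0$. Both $(\bar c_p)_p$ and $(\psi_p(\theta))_p$ annihilate the rigid fields.

For $e\in\{\pm e_1,\pm e_2\}$ we move the neutral term $\sum_p\psi_p(\theta(n)+e)\cdot q(n+p)$ from $n$ to $n+e$. This gives
\[
\sum_p\Delta\psi_p(\theta(n))\cdot q(n+p)\ \sim\ \sum_p\psi_p(\theta(n))\cdot(\Delta q)(n+p),
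\]
where $\Delta q$ is the five-point Laplacian within a layer. Rigid fields are affine, so \textit{each} term on the right is neutral. Moving the term with index $p$ to the site $n+p$, we obtain
\begin{equation}\label{osc}
\sum_p\Delta\psi_p(\theta(n))\cdot q(n+p)\ \sim\ \bigl(\Delta^{-1}(\gamma-\bar\gamma)\bigr)(\theta(n))\cdot(\Delta q)(n).
\end{equation}

\step5 The constant part of \eqref{onelattice}.

Let $D_i$ be the forward difference along the generator $p_i$ of $\Lambda_0$, where $p_1=e_1$, $p_2=e_2$ and $p_3=4e_3$. Define the neutral strains
\[
E_i=(E_i^v,E_i^b):=(D_iv-\omega\times Ap_i,\ D_ib).
\]
A field on a box is rigid if and only if $E_i$ and $D_i\omega$ vanish on all edges of the box. By linear algebra, $\sum_p\bar c_p\cdot q(n+p)$ is therefore a combination, with constant coefficients, of translates of $E_i$ and $D_i\omega$. We move all of them to $n$.

The terms $D_i\omega$ can be discarded. Indeed,
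\[
D_i\omega\times Ap_l-D_l\omega\times Ap_i=D_lE_i^v-D_iE_l^v\sim0,
\]
and the left-hand sides determine all the $D_i\omega$. To see the latter, suppose that a matrix $W$ satisfies $W\xi\times\xi'+\xi\times W\xi'=0$ for all $\xi,\xi'$. Then $(\mathrm{tr}\,W)I-W^\top=0$, and so $W=0$.

We conclude that
\begin{equation}\label{const}
\sum_p\bar c_p\cdot q(n+p)\ \sim\ \sum_{i=1}^3\sigma_i\cdot E_i(n)
\end{equation}
with constant vectors $\sigma_i=(\sigma_i^v,\sigma_i^b)$. Moves do not change the total coefficient of $q(n)$. Comparing the coefficients of $\omega$ in \eqref{const}, we find
\begin{equation}\label{torque}
-\sum_i\sigma_i^v\cdot(\omega\times Ap_i)=\bar\gamma\cdot(\omega,0,0)\qquad\forall\omega\in\R^3.
\end{equation}

\step6 The mean stress: we claim that $|\sigma_i|\lesssim|\F(g)|_\nu$.

For a linear map $B=(B^v,B^b):\R^3\to\R^3\times P$ consider the field
\[
u^B(s):=B^vs+\partial_\beta y_\varphi(s)\,B^bs .
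\]
Near a site $s_0$, it differs from an element of $J_\varphi$ by $B^v(s-s_0)+\partial_\beta y_\varphi(s)B^b(s-s_0)$. Hence a neutral family evaluated at $u^B$ is a $G_0$-invariant function of the site. By \eqref{transport}, its mean depends only on the equivalence class. For the same reason $q(n)=(0,Bn)+q'(\theta(n))$ with $|q'|\lesssim|B|$.

Evaluate the equivalences of Steps 3--5 at $u^B$ and take means. The terms $f\cdot\check u$ and \eqref{osc} contribute $O(|\F(g)|_\nu|B|)$, by \eqref{gamma} and \eqref{dioph}. The contribution of $q'$ to \eqref{const} has the same bound, by \eqref{torque}. Since sublattice $0$ contains half of the sites,
\begin{equation}\label{stress}
\sum_i\sigma_i\cdot Bp_i=2\bigl\langle\ell_s[u^B]\bigr\rangle+O\bigl(|\F(g)|_\nu|B|\bigr).
\end{equation}

Now we use the symmetry. Since $\partial_\alpha y_\varphi+\partial_\beta y_\varphi=A$ on $P$, the fields $u^B$ are the same as the fields
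\[
(\xi\cdot s)\,e_3+\partial_\alpha y_\varphi(s)B^\alpha s+\partial_\beta y_\varphi(s)B^\beta s,\qquad\xi\in\R^3,\quad B^\alpha,B^\beta:\R^3\to P.
\]
Modulo $J_\varphi$, the finite group $G/G_0$ acts on this space, and the functional $\langle\ell_s[\,\cdot\,]\rangle$ is invariant. So we may replace the field by its average over the group. Invariance under the reflections and the quarter turn forces $\xi$ to be vertical, and forces $B^\alpha$ and $B^\beta$ to be multiples of the projection onto $P$. Invariance under the screw motion then gives $B^\alpha=B^\beta$.

The averaged field is thus $\dot As$, with $\dot A=\mathrm{diag}(\dot a,\dot a,\dot a')$ and $|\dot A|\lesssim|B|$. By \eqref{transport}, the mean of $\Div T_0$ vanishes on every modulated structure. Hence $\langle\ell_s[\dot As]\rangle=\partial_A\I\cdot\dot A$, and the claim follows from \eqref{stress}.

\step7 Conclusion.

We have shown that
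\[
\ell_s=\mathcal R_s+\sum_{s'}(\tau_{ss'}-\tau_{s's}),
\]
where $\tau$ is neutral and the coefficients of $\mathcal R$ are $O(|\F(g)|_\nu)$ in $C^1$. Since $\ell$ is $G$-covariant, we can average over $G/G_0$ and assume that $\tau$ and $\mathcal R$ are $G$-covariant too. Let $T_1$ be given by \eqref{extension} with $t=0$, and set $T:=T_0+T_1$. Then (b) holds, and $d\widetilde V_s=\mathcal R_s$, which is (c).

The data $t$ and $\tau$ depend linearly on the values of $V$ and $dV$ on $\M_g$. These are $O(\e)$ in $C^{\nu-2}$, because $V^0$ and $dV^0$ vanish on $\M_0$. This gives (a).

Near $\M_g$ the cut-offs equal $1$. The derivatives of $Y_x$ at $X=Y_\varphi$ are obtained by implicit differentiation. They are smooth functions of finitely many values of $y_\varphi$ and of its $\varphi$-derivatives. So $d^2\widetilde V_s$ is built by the operations listed above, and (d) follows.
\end{proof}

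\subsection{Proof of Proposition~\ref{P2}: the exact two-scale solution}\label{S43}

We first solve the linearised and homogenised problem up to a quadratic error.

\begin{lemma}\label{L3}
If $\e$ is small and $g$ is smooth, there is a variation $\dot g=(\dot U,\dot A)$ of the modulation such that
\begin{align}
|\dot g|_m&\lesssim|\F(g)|_{m+\nu}+|g|_{m+\nu}|\F(g)|_\nu,\qquad0\leq m\leq29\nu,\label{N2}\\
|\F(g)+\F'(g)\dot g|_0&\lesssim|\F(g)|_\nu\,|\dot g|_0.\label{N3}
\end{align}
\end{lemma}

\begin{proof}
\step1 The Hessian of $\I$.

Take $\widetilde V$ from Proposition~\ref{P1} and put $Q_s:=d^2\widetilde V_s$. A variation $\dot g$ produces the displacement $u(s)=\dot As+K^i\dot U(\theta(s))$. By \eqref{transport}, the functions $V$ and $\widetilde V$ have the same mean on every modulated structure. Hence
\[
\I''(g)[\dot g,\dot g']=\langle Q_s[u,u']\rangle .
\]
Differentiating $d\widetilde V_s$ along $\M_g$ and using Proposition~\ref{P1}(c), we see that $Q_s[j,\cdot]$ is $O(|\F(g)|_\nu)$ for $j\in J_\varphi$ of unit size near $s$. It vanishes if $j$ is a translation. Therefore the form
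\[
\B(u,u'):=\bigl\langle Q_s[u-\pi_su,\,u'-\pi_su']\bigr\rangle
\]
satisfies
\begin{equation}\label{HB}
\bigl|\I''(g)[\dot g,\dot g']-\B(u,u')\bigr|\lesssim|\F(g)|_\nu\,|\dot g|_0\,|\dot g'|_0 .
\end{equation}

\step2 Change of variables.

Let $w$ be a horizontal $G_0$-invariant field, that is, a pair of functions $\T\to P$. We do not require any further symmetry yet. Put $w^i(s):=w(s)$ if $s$ is in sublattice $i$, and $w^i(s):=\sum_{s'}\eta_i(s,s')w(s')$ otherwise. Define
\[
(Lw)(s):=\partial_\alpha y_\varphi(s)\,w^0(s)+\partial_\beta y_\varphi(s)\,w^1(s).
\]
The operator $L$ commutes with $G$. It is $O(\e)$-close to the identity on $L^2$, hence invertible.

Let $Dw$ denote the differences $w(s+K^ie_l)-w(s)$, $l=1,2$. If $w$ is constant on each sublattice, then $Lw\in J_\varphi$. So in the expression $Lw-\pi_sLw$ we may replace $w(s')$, for $s'$ in sublattice $i$, by
\[
w(s')-\sum_{s''}\eta_i(s,s'')w(s'')=\sum_{s''}\eta_i(s,s'')\bigl(w(s')-w(s'')\bigr).
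\]
The field $w$ does not depend on the height within a sublattice. Hence each $w(s')-w(s'')$ is a sum of values of $\pm Dw$ along a lattice path, which we fix in terms of $s'-s''$.

It follows that $\B(Lw+\dot As,Lw'+\dot A's)$ is the mean of a finite-range bilinear form, with tame coefficients, in
\[
\Gamma:=(Dw,\dot A)\qquad\text{and}\qquad\Gamma':=(Dw',\dot A').
\]
We denote it by $\B(\Gamma,\Gamma')$. Let $\mathcal H$ be the $L^2$-closure of the set of all such $\Gamma$.

\step3 Coercivity.

First let $V=V^0$ and $g=0$. Then $T=0$, $L$ is the identity and $Q_s=Q_s^0$. By \eqref{Q0}, $Q^0_s[u,u]$ controls the square of each neutral functional that involves only sites within distance $7$ of $s$. We apply this to the symmetric part of the in-layer difference matrix of $u=w+\dot As$, written in the basis $K^ie_1,K^ie_2$, and to $u_3(s+4e_3)-u_3(s)=4\dot a'$. Since $Dw$ has mean zero,
\[
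\B(\Gamma,\Gamma)\gtrsim\|\mathrm{sym}\,Dw\|_{L^2}^2+|\dot A|^2 .
\]
Korn's inequality $\|Dw\|_{L^2}^2\leq2\|\mathrm{sym}\,Dw\|_{L^2}^2$ holds here. Indeed, on each Fourier mode $Dw$ is a complex matrix $\xi\otimes\lambda$ of rank one, and
\[
2|\mathrm{sym}(\xi\otimes\lambda)|^2=|\xi|^2|\lambda|^2+|\xi\cdot\bar\lambda|^2 .
\]
So $\B$ is coercive on $\mathcal H$. For general $V$ and $g$ its coefficients change by $O(\e)$, by Proposition~\ref{P1}(a). Hence $\B$ remains uniformly coercive.

\step4 Solution of the linear problem.

The field $L^*f$ is $G$-covariant. It is therefore odd in $\theta$, and has mean zero on each sublattice. Since $D^*D=-\Delta$,
\[
\langle f\cdot Lw'\rangle+\partial_A\I\cdot\dot A'=(\Gamma_0,\Gamma')_{L^2},\qquad\Gamma_0:=\bigl(-D\Delta^{-1}L^*f,\ \partial_A\I\bigr).
\]
The Lax--Milgram lemma yields a unique $\Gamma\in\mathcal H$ with
\[
\B(\Gamma,\Gamma')=-(\Gamma_0,\Gamma')_{L^2}\qquad\forall\,\Gamma'\in\mathcal H.
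\]
By uniqueness, $\Gamma$ is fixed by $G$.

Shifting $\beta$ acts on both copies of $\T$ by translations. This action is unitary, commutes with $D$ and preserves $\mathcal H$, and its generators define the Sobolev norms. We differentiate the equation with respect to $\beta$, as justified by difference quotients, and use coercivity. Writing $\|\B\|_{C^l}$ for the norm of the coefficients, we get
\[
\|\Gamma\|_{H^m}\lesssim\|\Gamma_0\|_{H^m}+\sum_{l=1}^m\|\B\|_{C^l}\|\Gamma\|_{H^{m-l}}.
\]
By interpolation, the sum is $\lesssim\|\B\|_{C^1}\|\Gamma\|_{H^{m-1}}+\|\B\|_{C^m}\|\Gamma\|_{L^2}$. As $\|\B\|_{C^1}\lesssim1$, induction on $m$ gives
\[
\|\Gamma\|_{H^m}\lesssim\|\Gamma_0\|_{H^m}+\|\B\|_{C^m}\|\Gamma_0\|_{L^2}.
\]
By \eqref{dioph} we have $\Gamma=(Dw,\dot A)$, where $w$ is recovered as $-\Delta^{-1}D^*(Dw)$. The field $Lw$ is $G$-covariant, so it has the form $K^i\dot U(\theta(s))$. This defines $\dot g$, and the preceding estimates give \eqref{N2}.

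Since $L$ is invertible on $L^2$, every variation $\dot g'$ arises from some $\Gamma'\in\mathcal H$. Hence $\B(u,u')=-\I'(g)[\dot g']$ for all $\dot g'$, and \eqref{N3} follows from \eqref{HB}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
Locally in $\theta$, the function $f$ is a finite sum of first derivatives of $V$, evaluated at finitely many points $y_\varphi(s')$. Hence, as long as $\e$ and $|\dot g|_\nu$ are small,
\begin{gather*}
|\F(0)|_0\lesssim\|V-V^0\|_k,\qquad|\F(g)|_{30\nu}\lesssim1+|g|_{30\nu},\qquad|\F(g)|_\nu\lesssim1,\\
|\F'(g)\dot g|_0\lesssim|\dot g|_0,\qquad|\F(g+\dot g)-\F(g)-\F'(g)\dot g|_0\lesssim|\dot g|_\nu^2 .
\end{gather*}
Let $\Pi_N$ be the truncation of $U$ to Fourier modes of length at most $N$. It preserves the symmetry. For large $N_0$ define
\[
N_{n+1}:=N_n^{3/2},\qquad g_0:=0,\qquad g_{n+1}:=g_n+\Pi_{N_n}\dot g_n,
\]
where $\dot g_n$ is given by Lemma~\ref{L3} at $g_n$. We claim that
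\begin{equation}\label{induction}
|g_n|_{30\nu}\leq N_n^{3\nu},\qquad|\F(g_n)|_0\leq N_n^{-10\nu},\qquad|g_n|_\nu\leq\sum_{l<n}N_l^{-8\nu}.
\end{equation}
For $n=0$ this holds if $\|V-V^0\|_k$ is small in terms of $N_0$. The last bound keeps $\e$ small throughout the iteration.

Assume \eqref{induction} for some $n$, and write $N=N_n$. Interpolation between the indices $0$ and $30\nu$ gives $|\F(g_n)|_\nu\lesssim N^{-19\nu/2}$. By \eqref{N2},
\[
|\dot g_n|_0\lesssim N^{-19\nu/2},\qquad|\dot g_n|_{29\nu}\lesssim N^{3\nu},\qquad\text{and hence}\qquad|\dot g_n|_\nu\lesssim N^{-9\nu}.
\]
Therefore $|g_{n+1}|_{30\nu}\lesssim N^{4\nu}$. By \eqref{N3},
\begin{align*}
|\F(g_{n+1})|_0&\lesssim|\F(g_n)|_\nu|\dot g_n|_0+|(1-\Pi_N)\dot g_n|_0+|\dot g_n|_\nu^2\\
&\lesssim N^{-19\nu}+N^{-26\nu}+N^{-18\nu}.
\end{align*}
Since $N_{n+1}^{3\nu}=N^{9\nu/2}$ and $N_{n+1}^{-10\nu}=N^{-15\nu}$, the bounds \eqref{induction} follow for $n+1$ when $N_0$ is large.

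The sequence $g_n$ converges in the norm $|\cdot|_\nu$. Its limit satisfies $\F(g)=0$ and $|g|_\nu\leq\sum_lN_l^{-8\nu}$. This is less than $\eta$ for large $N_0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{T1}, \ref{T2} and \ref{T3}: ground states}\label{S44}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $g$ be given by Proposition~\ref{P2}, so that $\e$ is as small as we wish. Let $\widetilde V$ be given by Proposition~\ref{P1}, and put $e_*:=\I(g)$. Then $|e_*|\lesssim\e$, and
\begin{equation}\label{critical}
\widetilde V=e_*,\qquad d\widetilde V=0\qquad\text{on }\M_g .
\end{equation}
Let $\rho\geq8$ bound the range of $\widetilde V$, and abbreviate $d_r(x):=d^g_r(X,x)$. Let $\delta_0>0$ be a small number, to be fixed below. We claim that for all $X$ and $x\in X$,
\begin{equation}\label{local}
\widetilde V(X,x)-e_*\geq c\,d_7(x)^2-C(\delta_0+\e\delta_0^{-2})\,d_{\rho+1}(x)^2,
\end{equation}
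with $c$ and $C$ independent of $\delta_0$ and $\e$.

\step1 The case $d:=d_{\rho+1}(x)\leq\delta_0$.

After an isometry, the particles on which $\widetilde V(X,x)$ depends have the form $y_\varphi(s')+u(s')$ with $|u|\leq d$, and $x$ corresponds to a site $s$. By \eqref{critical}, Taylor's formula and Proposition~\ref{P1}(a),
\[
\widetilde V(X,x)-e_*\geq\tfrac12Q^0_s[u,u]-C(\e+\delta_0)d^2 .
\]
By \eqref{Q0} we have $Q_s^0[u,u]\geq c\mu^2$, where $\mu=\max_{|s'-s|\leq15/2}|u(s')-j(s')|$ for some tangent vector $j$ to $\M_0$. Since $\mu\leq d$, the vector $j$ has size $O(d)$ near $s$.

Move $Y_\varphi$ within $\M_g$ by the parameters of $j$. Near $s$ its points are displaced by $j+O(\e d+d^2)$. Hence $d_7(x)\leq\mu+C(\e+\delta_0)d$, and \eqref{local} follows.

\step2 The case $d_{\rho+1}(x)>\delta_0$.

We have $d_7(x)\leq d^0_8(X,x)+C\e$. So Proposition~\ref{P1}(a) and (V2) give
\[
\widetilde V(X,x)-e_*\geq V^0(X,x)-C\e\geq c\,d_7(x)^2-C\e .
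\]
As $1\leq\delta_0^{-2}d_{\rho+1}(x)^2$, we obtain \eqref{local} again.

\step3 Summation.

Because of the hard core, a ball of fixed radius contains a bounded number of particles. Lemma~\ref{L1}(b) therefore yields
\begin{equation}\label{sum}
\sum_{x\in X}d_r(x)^2\leq C_r\sum_{x\in X}d_7(x)^2\qquad(r\geq7).
\end{equation}
Sum \eqref{local} over $x\in X$, and use \eqref{sum} with $r=\rho+1$. Choosing first $\delta_0$ and then $\e$ small, we absorb the negative term and get
\[
\E(X)-e_*\,\#X=\sum_{x\in X}\bigl(\widetilde V(X,x)-e_*\bigr)\geq\frac c2\sum_{x\in X}d_7(x)^2 .
\]
A second application of \eqref{sum} gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\step1 Parts (a) and (b).

The energy per particle of $Y\in\M_g$ is $\I(g)=e_*$, by equidistribution. The lower bound in (a) is contained in \eqref{main}. For the upper bound, let $X$ consist of $N$ points of $Y$ nearest to the origin. By \eqref{critical}, $\widetilde V(X,x)=e_*$ for all but $O(N^{2/3})$ particles, and $\widetilde V$ is bounded. Part (b) follows from \eqref{main} and Chebyshev's inequality.

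\step2 Part (c).

By Lemma~\ref{L1}(a), a period of $Y_\varphi$ has the form $At$, where $t\in P+4\Z e_3$ is a period of $S_\varphi$. Then $t^\parallel\in\Z^2\cap K\Z^2$, and this intersection is $\{0\}$ because $\sqrt2$ is irrational. Conversely, $4a'e_3$ is a period. The screw symmetry follows from $G$-covariance.

Let $X$ be periodic, with energy per particle $e(X)$. Apply \eqref{main} to $X\cap B_L(0)$, divide by the number of particles, and let $L\to\infty$. This shows that $e(X)-e_*$ is at least $c_7$ times the average of $d_7^g(X,x)^2$ over a period cell. If this average were zero, then $X\in\M_g$ by Lemma~\ref{L1}(b). This is impossible, since $X$ has three independent periods.
\end{proof}

For the last proof we need the rigidity estimate of \cite{FJM}. For each bounded connected Lipschitz domain $O\subset\R^3$ and each $v\in H^1(O;\R^3)$ there is $M\in\SO(3)$ with
\begin{equation}\label{FJM}
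\int_O|\nabla v-M|^2\leq C(O)\int_O\dist^2\bigl(\nabla v,\SO(3)\bigr).
\end{equation}
The constant $C(O)$ is invariant under translations and dilations of $O$.

\begin{proof}[Proof of Theorem~\ref{T3}]
Write $d(x):=d^g_{20}(X,x)$, and let $Y^x$ realise this distance. We consider only regular particles $x$ for which $O_x:=B_3(x)\cap\Omega^1$ is non-empty. The sets $O_x$ are open and connected, and they cover $\Omega^1$.

\step1 A consistent choice of frames.

Call an isometry $h$ a \textit{frame} at $x$ if $Y^x=h(Y_{(0,\beta)})$ for some $\beta$. By Lemma~\ref{L1}(a), the inverses of two distinct frames at $x$ either have different linear parts, related by an element of a fixed finite group, or differ by a non-zero vector of $A\Lambda_0$. So they are at distance at least $c$ in the supremum norm on $B_1(x)$.

If $O_x$ meets $O_{x'}$, then $Y^x$ and $Y^{x'}$ are $(d(x)+d(x'))$-close on $B_4(x)$. For small $\eta$, Lemma~\ref{L1}(a) then assigns to each frame $h$ at $x$ a unique frame $h'$ at $x'$ with
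\begin{equation}\label{frames}
\sup_{B_{10}(x)}|h^{-1}-h'^{-1}|\lesssim d(x)+d(x').
\end{equation}
By uniqueness, these assignments are bijections and are compatible on triple overlaps. Hence they define a covering space of $\Omega^1$. A three-dimensional ball with finitely many disjoint balls removed is simply connected, so this covering has a global section. It provides frames $h_x$ that satisfy \eqref{frames} on all overlaps. Their linear parts $M_x$ have the same determinant, which we may take to be $1$ after reflecting $X$.

\step2 Extension across the pores.

On $\Omega^1$ define
\[
v:=\sum_x\zeta(\cdot-x)\,h_x^{-1}\Big/\sum_x\zeta(\cdot-x).
\]
The denominator is bounded below by assumption. By \eqref{frames},
\begin{equation}\label{gradv}
|\nabla v-M_x^\top|\lesssim\sum_{|x'-x|<6}d(x')\qquad\text{on }O_x .
\end{equation}
Hence $\int_{\Omega^1}\dist^2(\nabla v,\SO(3))\lesssim\sum_xd(x)^2$.

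Following \cite[Lemma 4]{CCN}, we extend $v$ harmonically into each pore. Apply \eqref{FJM} on the shell of unit thickness around a pore, and let $M'$ be the resulting rotation. The map $\xi\mapsto v(\xi)-M'\xi$ is harmonic in the pore. Its Dirichlet integral there is at most $C_\rho$ times its Dirichlet integral over the shell. Summing over the pores, we get
\[
\int_\Omega\dist^2\bigl(\nabla v,\SO(3)\bigr)\leq C_\rho\sum_xd(x)^2 .
\]
Now \eqref{FJM} on $\Omega$ yields a rotation $M$ with $\int_\Omega|\nabla v-M^\top|^2\leq C_\rho\sum_xd(x)^2$. For $x\in\Omega^1$ the set $O_x$ has volume at least $c$. Combining this with \eqref{gradv}, and with \eqref{main} for $r=20$, completes the proof.
\end{proof}

\end{document}
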